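\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Dist}{Dist}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Supp}{Supp}
\newcommand{\sO}{\mathcal O}
\newcommand{\sE}{\mathcal E}
\newcommand{\sH}{\mathcal H}
\newcommand{\sM}{\mathcal M}
\newcommand{\sU}{\mathcal U}
\newcommand{\fa}{\mathfrak a}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\Fpb}{\overline{\mathbb F}_p}

\begin{document}
\title[On Lang's conjecture in characteristic $p>0$]{On Lang's conjecture for varieties of maximal Albanese dimension in characteristic $p>0$}
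\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be an abelian variety over an algebraically closed field of characteristic $p>0$. We prove that the geometric Lang conjecture holds for all varieties of general type with a separable, generically finite morphism to $A$ if and only if $A$ has no repeated isogeny factor defined over $\Fpb$. Wild ramification is allowed. The same condition is equivalent to a Bertini theorem for covers of $A$.
\end{abstract}
\maketitle

The special set $\Sp(X)$ of a projective variety $X$ is the closure of the union of the images of all non-constant rational maps from abelian varieties to $X$. The geometric Lang conjecture predicts that if $X$ is of general type, then $\Sp(X)\neq X$, and the subvarieties of $X$ which are not of general type lie in a proper closed subset (cf.\ \cite{Lang86}). In characteristic $0$ this was proved for subvarieties of abelian varieties by Ueno and Kawamata \cite{Ueno73,Kaw80}, and for all varieties of maximal Albanese dimension by Yamanoi \cite{Yam15}, using Nevanlinna theory and \cite{Kaw81}. Yamanoi's work is in turn an ingredient of recent progress on the geometric Bombieri--Lang conjecture \cite{XY23}.

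In characteristic $p>0$, subvarieties of abelian varieties were treated by Abramovich \cite{Abr94}. For covers one has to assume separability, since a purely inseparable cover of an abelian variety is dominated by an abelian variety, even when it is of general type. Graphs of Frobenius turn out to give separable counterexamples too. In this paper we determine the abelian varieties over which the conjecture is true.

We do not assume resolution of singularities. A Weil divisor is \emph{big} if a positive multiple is linearly equivalent to the sum of an ample and an effective divisor. A variety is \emph{of general type} if all its normal projective birational models have big canonical divisor. For smooth projective varieties this is the usual notion. The words ``separable'' and ``generically finite'' refer to the map onto the image. We call an abelian variety \emph{isotrivial} if it is isogenous to one defined over $\Fpb$. For a closed subset $Y$ of an abelian variety, $S(Y)$ is the largest abelian subvariety with $Y+S(Y)=Y$. Finally, $\Sp_B(X)$ is defined like $\Sp(X)$, using only maps from the abelian variety $B$.

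\begin{theorem}\label{t1}
Let $k$ be an algebraically closed field of characteristic $p>0$, and let $a:X\to A$ be a separable, generically finite morphism from a normal projective variety to an abelian variety over $k$. Let $B$ be a simple abelian variety. If $K_X$ is big and either
\begin{enumerate}
\item $B$ is not isotrivial, or
\item $B\times B$ is not an isogeny factor of $S(a(X))$, or
\item $a$ is finite and surjective, and every component of its branch divisor is ample,
\end{enumerate}
then $\Sp_B(X)\neq X$.
\end{theorem}

For instance, a surface of general type with separable, generically finite Albanese morphism contains only finitely many curves of geometric genus at most $1$, unless its Albanese variety is isogenous to $E\times E$ for an elliptic curve $E$ over $\Fpb$. The exceptions left by $(1)$ and $(2)$ all occur, so we obtain the following equivalence.

\begin{theorem}\label{t2}
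For an abelian variety $A$ over $k$, the following are equivalent.
\begin{enumerate}
\item There is no simple isotrivial $B$ such that $B\times B$ is an isogeny factor of $A$.
\item $\Sp(X)\neq X$ for every normal projective variety $X$ of general type with a separable, generically finite morphism to $A$.
\item In every such $X$, the subvarieties which are not of general type lie in a proper closed subset.
\item Let $\pi:X\to A$ be any finite surjective morphism whose pullback by every isogeny is irreducible. Then there are proper abelian subvarieties $A_1,\dots,A_r$ such that $\pi^{-1}(x+C)$ is irreducible for every $x\in A$ and every abelian subvariety $C$ contained in no $A_j$.
\end{enumerate}
\end{theorem}

Statement $(4)$ is the abelian analogue of the toric Bertini theorem of \cite{Zan10,FMZ18}, a weaker form of which was proved in characteristic $p$ in \cite{GHM21}.

When $(1)$ holds, the inseparable case is also settled. Let $a:X\to A$ be generically finite, and let $X^s$ be the normalization of $a(X)$ in its separable closure in $k(X)$. Rational maps to $X^s$ lift to $X$ after composing with a power of Frobenius. So by \eqref{t1} and \eqref{prop:not_big}, $\Sp(X)\neq X$ if and only if $K_{X^s}$ is big. When $(1)$ fails, we do not classify the individual $X$ with $\Sp(X)=X$.

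\medskip
\noindent{\bf Outline of the proof.} Suppose for simplicity that $a$ is finite and surjective, and that a dense set of cosets $x_i+B_i$ lifts to $X$. The ramification divisor is big, so the lifts meet it in large degree. As in the characteristic $0$ strategy of \cite{Yam04,Yam15}, we contradict this by showing that they meet it only over a set of codimension $2$, and that such intersections are small. Lemmas \ref{lem:gcd} and \ref{lem:mult} are algebraic counterparts of estimates from those papers. Each half needs a further argument in characteristic $p$.

For the first half, tangency to the branch divisor does not control wild ramification. Instead we let the invariant differential operators of $A$ act on $k(X)$. Those tangent to $B_i$ preserve regularity along the lift. Using the compactness of $\End(A)\otimes\bZ_p$, we find finitely many rational functions whose poles keep all the lifts away from a dense open subset of the ramification divisor \eqref{prop:local}.

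For the second half, the cosets may meet the branch divisor everywhere with unbounded multiplicity. We take a minimal subvariety carrying a positive proportion of the intersection, and we compare its stabilizer with the kernel of a projection $B_i\to B_i'$. This shows that the projection is a high power of Frobenius up to an isogeny of bounded degree, which forces $B_i$ to be isotrivial \eqref{prop:count}. The use of ultrapowers and of the fields $K^{p^w}$ here is in the spirit of \cite{Hru96}.

To deduce \eqref{t2} we also need the characterization of abelian varieties by Cartier modules from \cite{HP13,HP16,HPZ17}.

\section{Proof of the main results}

We work over $k$ as in \eqref{t1}. We write $F^m$ for the $m$-th relative Frobenius and $A[F^m]$ for its kernel. The \emph{height} of an infinitesimal subgroup scheme of $A$ is the least $m$ such that it lies in $A[F^m]$. The stabilizer group scheme of a closed subscheme $W$ is $\Stab(W)$. We freely use Chow's theorem: extending a separably closed base field creates no new homomorphisms of abelian varieties and no new abelian subvarieties \cite[\S 3]{Con06}.

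Let $\Dist(A)=\bigcup_m\sO(A[F^m])^\vee$ be the algebra of invariant differential operators on $A$. A homomorphism $\varphi:B\to A$ induces an algebra homomorphism $\varphi_*:\Dist(B)\to\Dist(A)$. If $\varphi$ is surjective, then it is faithfully flat, and so $\varphi_*$ is surjective. Since $p^m$ kills $A[F^m]$, the ring $\Lambda=\End(A)\otimes\bZ_p$ acts on $\Dist(A)$, and the action of $\lambda$ on $\sO(A[F^m])^\vee$ depends only on $\lambda$ modulo $p^m$. As the product in $\Dist(A)$ is induced by addition on $A$, we have
\begin{equation}\label{eq:sum}
(\lambda+\lambda')_*\Dist(A)\subseteq\lambda_*\Dist(A)\cdot\lambda'_*\Dist(A),\qquad (p\lambda)_*\Dist(A)=\lambda_*\Dist(A).
\end{equation}

\begin{proposition}\label{prop:local}
Let $A$ act on a smooth variety $Y$, and let $\pi:X\to Y$ be finite, surjective and separable, with $X$ normal. Let $R\subset X$ be a prime divisor along which $\pi$ is not \'etale. Then there is a dense open subset $R^\circ\subseteq R$ with the following property. Let $f:B\to X$ be a morphism from an abelian variety such that $\pi f=\varphi+y$ for a homomorphism $\varphi:B\to A$ and a point $y\in Y$. If $f(B)$ meets $R^\circ$, then $f(B)\subseteq R$.
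\end{proposition}

\begin{proof}
Choose a smooth affine open set $U$ meeting $R$ such that $\pi$ is \'etale on $U\setminus R$ and the ideal of $R\cap U$ is generated by one function $r$. The action of $A[F^m]$ lifts uniquely to the \'etale $Y$-scheme $U\setminus R$. So $\Dist(A)$ acts on $\sO(U)[1/r]$. Put
\[
\fa=\{\lambda\in\Lambda\mid \lambda_*\Dist(A)\text{ preserves }\sO(U)\}.
\]
By \eqref{eq:sum}, $\fa$ is a $\bZ_p$-submodule and $\Lambda/\fa$ is torsion free.

The set $\Lambda^\circ=\Lambda\setminus(\fa+p\Lambda)$ is compact. For each $\lambda\in\Lambda^\circ$ there are $\partial\in\Dist(A)$ and $z\in\sO(U)$ with $(\lambda_*\partial)z\notin\sO(U)$, and this function is locally constant in $\lambda$. Hence there are finitely many functions
\[
h_j=g_j/r^{e_j},\qquad g_j\in\sO(U)\setminus(r),\quad e_j>0,
\]
such that for every $\lambda\in\Lambda^\circ$ some $h_j$ is of the form $(\lambda_*\partial)z$. Let $R^\circ$ be the subset of $R\cap U$ where no $g_j$ vanishes.

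Suppose that $f(b)\in R^\circ$ and $f(B)\not\subseteq R$. By the uniqueness of infinitesimal liftings, $f$ is $B[F^m]$-equivariant over $U\setminus R$. Thus
\begin{equation}\label{eq:equivariant}
f^*\big((\varphi_*\partial)z\big)=\partial(f^*z)\qquad\text{for }\partial\in\Dist(B),\ z\in\sO(U).
\end{equation}
By Poincar\'e reducibility there is $\beta\in\End(A)$ with image $\varphi(B)$. Then $\beta_*\Dist(A)=\varphi_*\Dist(B)$.

\emph{Suppose first that $\beta\notin\fa$.} Write $\beta=\alpha+p^e\lambda$ with $\alpha\in\fa$ and $\lambda\in\Lambda^\circ$. By \eqref{eq:sum},
\[
\lambda_*\Dist(A)\subseteq\varphi_*\Dist(B)\cdot\alpha_*\Dist(A).
\]
So some $h_j$ is a sum of functions $(\varphi_*\partial)z$ with $z\in\sO(U)$. By \eqref{eq:equivariant}, $f^*h_j$ is regular at $b$. This is impossible, because $f^*r$ vanishes at $b$ and $f^*g_j$ does not.

\emph{Suppose next that $\beta\in\fa$.} Then each $B[F^m]$ acts on all of $U$, compatibly with $\pi$. It therefore preserves the zeroth Fitting ideal of $\Omega_{U/Y}$, which is $(r^e)$ for some $e>0$. By \eqref{eq:equivariant}, $\partial(f^*r^e)$ vanishes at $b$ for all $\partial\in\Dist(B)$. So the Taylor series of $f^*r^e$ at $b$ is zero, contradicting $f(B)\not\subseteq R$.
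\end{proof}

We now study intersections of abelian subvarieties with subschemes that vary in a bounded family. An ultrapower is a convenient way to record such families.

\begin{notation}\label{notation}
Fix an ultrafilter $\sU$ on a set $I$. ``Almost all $i$'' refers to $\sU$, and limits are taken along $\sU$. Let $k^*=k^I/\sU$, an algebraically closed field, and let $A^*=A\otimes_kk^*$. A closed subscheme $W\subseteq A^*$ is a $k^*$-point of a Hilbert scheme. So it is the same as a family of subschemes $W_i\subseteq A$ with constant Hilbert polynomial, defined for almost all $i$. By constructibility, this correspondence respects inclusions, dimensions, intersections, images, preimages and translations.

A family of abelian subvarieties $B_i\subseteq A$, of arbitrary degrees, is \emph{generating} if no proper abelian subvariety of $A$ contains almost all the $B_i$.
\end{notation}

\begin{lemma}\label{lem:dense}
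If $(B_i)$ is generating and $W\subseteq A^*$ is a closed subscheme with $B_i\subseteq W_i$ for almost all $i$, then $W=A^*$.
\end{lemma}

\begin{proof}
The group $\prod B_i(k)/\sU\subseteq W(k^*)$ is divisible, so its closure is an abelian subvariety of $A^*$. This subvariety is defined over $k$ and contains almost all the $B_i$. Hence it is $A^*$.
\end{proof}

\begin{defn}\label{def:mass}
Fix a generating family $(B_i)$ and a very ample divisor $H$ on $A$. Fix also homomorphisms $\delta_i:\NS(B_i)\to\mathbb R$, non-negative on effective classes, with $\delta_i(H|_{B_i})$ bounded. Let $W\subsetneq A^*$ be a closed subscheme. For a prime divisor $\Gamma\subset B_i$, let $\ord_\Gamma W_i$ be the order along $\Gamma$ of the ideal of $W_i\cap B_i$. For a closed subset $\Sigma\subseteq A^*$ put
\[
\mu(W,\Sigma)=\lim_i\sum_{\Gamma\subseteq\Sigma_i}(\ord_\Gamma W_i)\,\delta_i(\Gamma),\qquad\mu(W)=\mu(W,A^*).
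\]
\end{defn}

The sums are defined by \eqref{lem:dense}. The limits are finite, since $W$ lies in some $E\in|lH|$, and $\mu(E)=l\lim\delta_i(H|_{B_i})$. Closed subsets are given their reduced structure.

Let $q:A\to A'$ be a surjective homomorphism, and let $\theta_i:B_i\to B_i':=q(B_i)$ be its restrictions. We equip $A'$ with the generating family $(B_i')$ and the homomorphisms $\delta_i\circ\theta_i^*$. Since the $\theta_i$ are flat, $\mu(q^{-1}W,q^{-1}\Sigma)=\mu(W,\Sigma)$.

\begin{lemma}\label{lem:gcd}
If $W\subseteq A^*$ has codimension at least $2$, then $\mu(W)=0$.
\end{lemma}

\begin{proof}
We may assume that $n=\dim A\geq2$. The translates of $W$ form a flat family. So there is a constant $c$ with $h^0(W+\tau,lH)\leq cl^{n-2}$ for all $\tau\in A(k^*)$ and $l\geq1$.

Fix $m>0$. For almost all $i$, choose $\tau_{1,i},\dots,\tau_{m,i}\in B_i(k)$ such that the translates by these points of the prime divisors of $B_i$ contained in $W_i$ are all distinct. A general choice will do. These points define $\tau_1,\dots,\tau_m\in A(k^*)$. Let $l=\lfloor\sqrt{cm}\rfloor+1$. Then $h^0(A^*,lH)\geq l^n>mcl^{n-2}$, so some $E\in|lH|$ contains all the schemes $W+\tau_j$. Translation does not change $\delta_i$, and hence
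\[
m\mu(W)\leq\mu(E)\leq(\sqrt{cm}+1)\lim\delta_i(H|_{B_i}).
\]
Now let $m\to\infty$.
\end{proof}

\begin{lemma}\label{lem:mult}
Let $D\subset A^*$ be a prime divisor with $S(D)=0$. Then there are a closed subscheme $W$ of codimension at least $2$ and an integer $c_0$ such that, for almost all $i$ and every prime divisor $\Gamma\subset B_i$,
\[
\ord_\Gamma D_i\leq\ord_\Gamma W_i+c_0.
\]
\end{lemma}

\begin{proof}
Choose $m$ with $p^m$ greater than the order of $\Stab(D)$. The groups $N_i=B_i[F^m]$ define a subgroup scheme $N\subset A^*$ which is not contained in $\Stab(D)$. So $W=\{x\mid x+N\subseteq D\}$ is a proper closed subscheme of the integral scheme $D$. If $g$ is a local equation of $D_i$, then $W_i$ is defined by the functions $\partial g$ with $\partial\in\sO(N_i)^\vee$. These operators commute with restriction to $B_i$ and have order at most $c_0=p^m\dim A$. Hence they lower $\ord_\Gamma$ by at most $c_0$.
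\end{proof}

We will use the following observation twice. Let $K$ be a field and $K_0=\bigcap_wK^{p^w}$. Then finitely many elements of $K$ which are linearly independent over $K_0$ are linearly independent over $K^{p^w}$ for $w\gg0$. Indeed, the $K$-spans of the spaces of relations over $K^{p^w}$ decrease with $w$, and the reduced echelon basis of their stable value has entries in $K_0$.

\begin{lemma}\label{lem:isotrivial}
Let $A$, $A'$, $B$ be abelian varieties and $d$ an integer. Suppose that for arbitrarily large $w$ there are abelian subvarieties $C\subseteq A$ and $C'\subseteq A'$ isogenous to $B$, and an isogeny $\psi:C^{(p^w)}\to C'$ of degree $d$. Then $B$ is isotrivial.
\end{lemma}

\begin{proof}
The abelian subvarieties of $A'$ fall into finitely many isomorphism classes \cite{LOZ96}. So we may assume that $C'$ is a fixed abelian variety, with a polarization $\lambda$. Let $M$ be the coarse moduli space over $\Fpb$ of abelian varieties of dimension $\dim B$ with a polarization of degree $d^2\deg\lambda$. Let $T\subseteq M(k)$ be the set of pairs $(E,\psi^*\lambda)$, where $\psi:E\to C'$ is any isogeny of degree $d$. These isogenies correspond to the subgroup schemes of order $d$ in the dual of $C'$, so $T$ is constructible. Write $T$ as a finite union of pieces of the form $\{g_1=\dots=g_s=0,\ h\neq0\}$, each inside an affine open subset of $M$ defined over $\Fpb$.

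Choose a finitely generated extension of $\Fpb$ over which $A$ and all the $g_j$ are defined, and let $K\subseteq k$ be its separable closure. Then $\bigcap K^{p^w}=\Fpb$. Write $g_j=\sum_lc_lg_{jl}$, with the $g_{jl}$ defined over $\Fpb$ and the $c_l\in K$ linearly independent over $\Fpb$. Take $w$ as in the statement, so large that the $c_l$ are linearly independent over $K^{p^w}$.

The subvariety $C$ is defined over $K$. So $C^{(p^w)}$ and all its polarizations are defined over the separably closed field $K^{p^w}$. Thus one of the pieces of $T$ contains a $K^{p^w}$-point, and all the corresponding $g_{jl}$ vanish there. The set $\{g_{jl}=0\text{ for all }j,l,\ h\neq0\}$ is therefore a non-empty open subset of a scheme defined over $\Fpb$, and it lies in $T$. It contains an $\Fpb$-point, which gives an abelian variety over $\Fpb$ isogenous to $B$.
\end{proof}

\begin{proposition}\label{prop:count}
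In the setting of \eqref{def:mass}, assume that the $B_i$ are isogenous to a simple abelian variety $B$. Let $D\subset A^*$ be a prime divisor and $\Sigma\subsetneq D$ a closed subset with $\mu(D,\Sigma)>0$. Then $B$ is isotrivial, $B\times B$ is an isogeny factor of $A$, and $S(D)\neq0$.
\end{proposition}

\begin{proof}
Since $(B_i)$ is generating, $A$ is isogenous to a power of $B$. Since $\Sigma_i$ contains a divisor of $B_i$ and has codimension at least $2$ in $A$, we have $\dim A>\dim B$. This gives the second assertion.

Choose $\Sigma$ minimal with $\mu(D,\Sigma)>0$. Then $\Sigma$ is irreducible. Let $q:A\to A'=A/S(D)$ be the quotient. Then $D=q^{-1}D'$ for a prime divisor $D'$ with $S(D')=0$, and almost all the maps $\theta_i:B_i\to B_i'$ are isogenies. Let $W$ and $c_0$ be given by \eqref{lem:mult} for $D'$.

\emph{First we show that $q(\Sigma)=D'$.} Otherwise $q(\Sigma)$ has codimension at least $2$, and \eqref{lem:gcd} gives
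\[
\mu(D,\Sigma)\leq\mu(D',q(\Sigma))\leq\mu(W)+c_0\,\mu(q(\Sigma))=0.
\]
As $\Sigma\neq D$, it follows that $S(D)\neq0$. It also follows that $S(\Sigma)\subseteq S(D)$. To prove that $B$ is isotrivial we may therefore replace $A$ by $A/S(\Sigma)$. Then $\Sigma$ is still minimal, and both $\Stab(\Sigma)$ and $\Stab(D')$ are finite.

\emph{Next we show that $\ker\theta_i$ has a bounded number of $k$-points.} Let $G=\prod(\ker\theta_i)(k)/\sU$. Translation by a point of $\ker\theta_i$ preserves $B_i$ and $D_i$. So $\mu(D,\Sigma'+\tau)=\mu(D,\Sigma')$ for all $\tau\in G$ and all closed sets $\Sigma'$. By minimality, $\mu(D,\cdot)$ vanishes on the intersection of two distinct $G$-translates of $\Sigma$. Hence there are at most $\mu(D)/\mu(D,\Sigma)$ such translates. Since $\Stab(\Sigma)$ is finite, so is $G$, as required.

Let $K_i$ be the identity component of $\ker\theta_i$. Let $u_i$ be its height, and let $w_i$ be the largest integer with $B_i[F^{w_i}]\subseteq K_i$. Choose $c$ greater than the heights of the identity components of $\Stab(\Sigma)$ and $\Stab(D')$.

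\emph{We claim that $u_i-w_i<2c$ for almost all $i$.} Suppose not. Put $e_i=u_i-c$, and define $N_i\subset B_i$ and $N_i'\subset B_i'$ by
\[
N_i^{(p^{e_i})}=F^{e_i}(K_i),\qquad N_i'=\theta_i\big(B_i[F^{w_i+c}]\big).
\]
The first formula defines $N_i$ because $k$ is perfect, and $N_i$ has height exactly $c$. Write $\theta_i=\psi_i\circ F^{w_i}$. The isogeny $\psi_i$ does not kill the kernel of $F$, so $N_i'$ also has height exactly $c$. In particular these groups have bounded order, and they define subgroup schemes $N\not\subseteq\Stab(\Sigma)$ and $N'\not\subseteq\Stab(D')$ over $k^*$. Since $\Sigma$ and $D'$ are integral and $q(\Sigma)=D'$, the sets
\[
\Sigma^1=\{x\in\Sigma\mid x+N\subseteq\Sigma\},\qquad\Sigma^2=\{x\in\Sigma\mid q(x)+N'\subseteq D'\}
\]
are proper closed subsets of $\Sigma$.

Let $\Gamma\subseteq\Sigma_i$ be a prime divisor of $B_i$, and let $\Gamma'=\theta_i(\Gamma)$. The components of $\theta_i^*\Gamma'$ are translates of $\Gamma$, and they all have the same multiplicity $p^v$. The divisor $p^v\Gamma$ is pulled back from $B_i/K_i$, so it is $K_i$-invariant. Recall also that $p^eE=(F^e)^*E^{(p^e)}$ for any divisor $E$. At least one of the following two cases occurs.
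\begin{itemize}
\item If $v\leq e_i$, then $p^{e_i}\Gamma$ is $K_i$-invariant. By faithful flatness, $\Gamma^{(p^{e_i})}$ is invariant under $F^{e_i}(K_i)$. So $\Gamma$ is $N_i$-invariant, and $\Gamma\subseteq\Sigma^1_i$.
\item If $v\geq w_i+c$, then $\theta_i^*\Gamma'$ is invariant under $B_i[F^{w_i+c}]$. By faithful flatness, $\Gamma'$ is $N_i'$-invariant, and $\Gamma\subseteq\Sigma^2_i$.
\end{itemize}
Thus $\mu(D,\Sigma)\leq\mu(D,\Sigma^1)+\mu(D,\Sigma^2)=0$. This contradiction proves the claim.

It follows that $\psi_i:B_i^{(p^{w_i})}\to B_i'$ has the same degree for almost all $i$. If $w_i$ were bounded for almost all $i$, then $\deg\theta_i$ would be bounded by some $d$. Pulling back the inequality of \eqref{lem:mult} would give
\[
\mu(D,\Sigma)\leq\mu(q^{-1}W)+c_0d\,\mu(\Sigma),
\]
which is zero by \eqref{lem:gcd}. So $\lim w_i=\infty$, and $B$ is isotrivial by \eqref{lem:isotrivial}.
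\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Suppose that $\Sp_B(X)=X$, and let $Y=a(X)$. Replacing $X$ by the normalization of $Y$ in $k(X)$ preserves this equality and the bigness of $K_X$. So we may assume that $a$ is finite. Then rational maps from $B$ to $X$ are morphisms. Let $(f_i)_{i\in I}$ be the set of non-constant ones. Since $X$ is irreducible, there is an ultrafilter on $I$ such that, for every proper closed subset $Z\subset X$, we have $f_i(B)\not\subseteq Z$ for almost all $i$.

Write $af_i=x_i+\varphi_i$, where $\varphi_i$ is an isogeny from $B$ onto an abelian subvariety $B_i$. Let $x\in A(k^*)$ be the class of $(x_i)$. Let $A_0$ be the smallest abelian subvariety containing almost all the $B_i$, so that $(B_i)$ is generating in $A_0$. By \eqref{lem:dense}, applied to $(Y_{k^*}-x)\cap A_0^*$, we have $x_i+A_0\subseteq Y$ for almost all $i$. The closed set $\{y\mid y+A_0\subseteq Y\}$ thus contains almost all the $af_i(B)$, so it equals $Y$. Hence $Y$ is an $A_0$-torsor over $T=Y/A_0$. By the choice of the ultrafilter, $x$ lies over the generic point of $T$.

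Choose a smooth dense open subset of $T$ with trivial canonical bundle, and let $Y^\circ$ and $X^\circ$ be its preimages. Each $f_i(B)$ lies over a single point of $T$, so $f_i(B)\subseteq X^\circ$ for almost all $i$. As $Y^\circ$ is smooth with trivial canonical bundle, $K_{X^\circ}$ is linearly equivalent to the ramification divisor $R$ of $X^\circ\to Y^\circ$. Let $R_j$ be the components of $R$, and let $R_j^\circ$ be given by \eqref{prop:local} for the action of $A_0$. The set $\Sigma=\bigcup_ja(R_j\setminus R_j^\circ)$ has codimension at least $2$ in $Y^\circ$. For almost all $i$ the image $f_i(B)$ lies in no $R_j$, and therefore
\begin{equation}\label{eq:avoid}
f_i^{-1}(\Supp R)\subseteq(af_i)^{-1}(\Sigma).
\end{equation}

Let $H$ be very ample on $A$. Since $K_X$ is big, $a^*H$ has a rational section $s$ on $X^\circ$ with $\Div s\leq mR$ for some $m>0$. Choose an effective Cartier divisor $\Delta$ on $Y^\circ$, supported on $a(\Supp R)$, with $a^*\Delta\geq mR$. By normality, $s^{-1}$ is regular outside $\Supp R$, and it becomes regular everywhere after multiplication by a local equation of $a^*\Delta$. Hence, for almost all $i$, the divisor of $f_i^*s$ is at most the part of $(af_i)^*\Delta$ supported on $f_i^{-1}(\Supp R)$.

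Fix an ample divisor $L$ on $B$, let $b=\dim B$, and set
\[
\delta_i(E)=\frac{\varphi_i^*E\cdot L^{b-1}}{\varphi_i^*H\cdot L^{b-1}}.
\]
Since $x$ lies over the generic point of $T$, the scheme $\Delta_x=(\Delta_{k^*}-x)\cap A_0^*$ is a divisor, and $\Sigma_x=(\Sigma_{k^*}-x)\cap A_0^*$ has codimension at least $2$ in $A_0^*$. The divisor of $f_i^*s$ is numerically equivalent to $\varphi_i^*H$. So the previous paragraph and \eqref{eq:avoid} give $\mu(\Delta_x,\Sigma_x)\geq1$. Thus $\mu(D,D\cap\Sigma_x)>0$ for some component $D$ of $\Delta_x$.

By \eqref{prop:count}, $B$ is isotrivial and $B\times B$ is an isogeny factor of $A_0\subseteq S(Y)$. This contradicts $(1)$ and $(2)$. Moreover $S(D)\neq0$. As $x+D$ is a component of a geometric generic fiber of $\Delta\to T$, it dominates a component of $\Delta$. The closure of that component is invariant under $S(D)$, which contradicts $(3)$.
\end{proof}

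We turn to \eqref{t2}. The next lemma is proved in \cite{HPZ17} for smooth varieties, and in \cite{HP16} for normal varieties under assumptions on $\deg a$ or on $A$. We need it for all normal varieties, so we go through the argument of \cite{HPZ17} in that setting.

\begin{lemma}\label{lem:kappa0}
Let $X$ be a normal projective variety with a separable, generically finite morphism $a:X\to A$. If $h^0(mK_X)\leq1$ for all $m>0$, then $a(X)$ is a translate of an abelian subvariety, and its normalization in $k(X)$ is \'etale over it.
\end{lemma}

\begin{proof}
We may assume that $a(X)$ contains $0$ and generates $A$. Then $\hat A(k)\to\operatorname{Pic}X$ has finite kernel. In this proof $F$ is the absolute Frobenius. Let $\sM=a_*\omega_X$. The trace maps $F^e_*\sM\to\sM$ are surjective at the generic point of $a(X)$.

Let $\Phi$ be Grothendieck duality on $A$ followed by the Fourier--Mukai transform. It is an anti-equivalence of derived categories. The complexes $\Phi_e=\Phi(F^e_*\sM)$ lie in degrees $[-\dim A,0]$ and form a direct system. The following facts hold for any Cartier module $\sM$ \cite[Theorem 3.1.1, Corollary 3.2.1]{HP13}. The system is obtained from $\Phi_0\to\Phi_1$ by iterated pullback under the Verschiebung. We have $\varinjlim\sH^j(\Phi_e)=0$ for $j<0$. Lastly, $H^0(\sM\otimes P^{-1})\neq0$ for all $P\in\Supp\sH^0(\Phi_0)$.

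Let $\Phi'$ be the image of $\sH^0(\Phi_0)$ in $\varinjlim\sH^0(\Phi_e)$. It embeds in its pullback under the Verschiebung, so $\Supp\Phi'$ is stable under multiplication by $p$. Hence a component $Z$ of maximal dimension lies in a torsion translate of the abelian subvariety generated by $Z-Z$ \cite[Lemma 1.1]{HPZ17}. If $\dim Z>0$, then for large and divisible $m$ infinitely many $m$-tuples in $Z$ have sum zero. They give infinitely many ways to write the unique member of $|mK_X|$ as a sum of $m$ effective divisors, which is impossible. So $\Supp\Phi'$ is a finite set of torsion points. Thus $\Phi'=\Phi(\sE)$, where $\sE$ is an iterated extension of torsion line bundles.

For $e\gg0$, the map from the fiber of $\Phi_0\to\Phi'$ to $\Phi_e$ vanishes on $\sH^0$, so it factors through $\tau_{<0}\Phi_e$. For $e'\gg e$, the map $\tau_{<0}\Phi_e\to\tau_{<0}\Phi_{e'}$ is a composite of $\dim A$ maps which vanish on cohomology sheaves, so it is zero. Hence $\Phi_0\to\Phi_{e'}$ factors through $\Phi'$. In other words, the trace factors as
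\[
F^{e'}_*\sM\to\sE\to\sM.
\]
The first map is non-zero, so $\sM$ is not torsion and $a$ is surjective. The second map is generically surjective.

Choose an isogeny $\rho:A_1\to A$ with $\rho^*\sE$ trivial \cite[Lemma 1.3]{HPZ17}. Let $X_1$ be the normalization of a component of $X\times_AA_1$. The global sections of the pullback of $K_X$ to $X_1$ span its generic stalk over $k(A_1)$. Since $X_1\to X$ is finite, they are all proportional over $k$. Hence $k(X_1)=k(A_1)$. So the separable extension $k(X)/k(A)$ lies in the function field of the \'etale part of $\rho$.
\end{proof}

\begin{proposition}\label{prop:not_big}
Let $X$ be a normal projective variety with a separable, generically finite morphism $a:X\to A$. If $K_X$ is not big, then $\Sp(X)=X$. If moreover $a$ is finite and surjective, then its branch divisor is invariant under a non-zero abelian subvariety.
\end{proposition}

\begin{proof}
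For a normal projective model $X'\to X$, consider the field generated by the ratios of sections of the divisors $mK_{X'}$, and let $K$ be its algebraic closure in $k(X)$. Its transcendence degree is less than $\dim X$, and it can only shrink on higher models. So we may assume that it is the same on all higher models. By flattening \cite{RG71}, we may also assume that there is an equidimensional morphism $g:X'\to W$, with $W$ normal and projective and $k(W)=K$.

Choose $s_0,\dots,s_r\in H^0(mK_{X'})$ such that $K$ is algebraic over $k(s_1/s_0,\dots,s_r/s_0)$. The least common polar divisor $M$ of these ratios on $W$ is big, and $g^*M\leq\Div s_0$ by equidimensionality. Hence a multiple of $K_{X'}$ is linearly equivalent to the sum of an effective divisor and the pullback of an ample divisor on $W$. So every ratio of pluricanonical sections on the generic fiber $X'_\eta$ is such a ratio on $X'$, and it lies in $K$. That is, $h^0(lK_{X'_\eta})\leq1$ for all $l>0$.

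Let $G$ be the normalization of the reduced geometric generic fiber. By \cite[Theorem 4.2]{Tan18}, the pullback of $K_{X'_\eta}$ is linearly equivalent to $K_G$ plus an effective divisor. So $h^0(lK_G)\leq1$ for all $l>0$. The map from $G$ to $A_{\bar K}$ is generically unramified, because $a$ is. By \eqref{lem:kappa0}, $G$ is birational to an \'etale cover of a translate of a non-zero abelian subvariety $S\subseteq A$. Spreading out shows that $\Sp(X)=X$.

Now let $a$ be finite and surjective. Then $G$ is birational to a component of a geometric generic fiber of $X\to A/S$, and all such components are conjugate. So the normalization of that fiber is \'etale over the corresponding translate of $S$. Finite \'etale covers are unaffected by purely inseparable base change, and $X$ is normal. Hence $a$ is \'etale over the generic point of $A/S$, and its branch divisor is $S$-invariant.
\end{proof}

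\begin{proposition}\label{prop:directions}
Assume that $A$ satisfies condition $(1)$ of \eqref{t2}. Let $X$ be a normal projective variety with a separable, generically finite morphism $a:X\to A$.
\begin{enumerate}
\item If $K_X$ is big, then $\Sp(X)\neq X$.
\item Suppose that $a$ is finite, surjective and not \'etale. Then there are finitely many proper abelian subvarieties of $A$ with the following property. If $f$ is a morphism from an abelian variety to $X$ and $af$ has image $x+C$, then one of them contains $C$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $f$ be a non-constant rational map from an abelian variety to $X$ whose image meets the quasi-finite locus of $a$. Then $af$ is non-constant on the general translates of some simple abelian subvariety $B$, and $B$ is an isogeny factor of $A$. So the image of $f$ lies in $\Sp_B(X)$. This set depends only on the isogeny class of $B$, and there are finitely many such classes. Thus $(1)$ follows from \eqref{t1}.

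For $(2)$, note first that the conclusion holds for the cosets $x+C$ contained in any fixed proper closed subset $Z\subset A$. Otherwise, for a suitable ultrafilter, there would be cosets $x_i+C_i\subseteq Z$ with $(C_i)$ generating, contradicting \eqref{lem:dense}. If $K_X$ is big, we apply this to $Z=a(\Sp(X))$.

If $K_X$ is not big, we use induction on $\dim A$. By \eqref{prop:not_big}, the branch divisor is invariant under some $S\neq0$. By purity, $a$ is \'etale over its complement. Choose an isogeny $\rho:S\times A'\to A$ extending the inclusion of $S$. The preimage of the complement is $S\times U'$ for an open set $U'\subseteq A'$. Since $S$ is proper, $\pi_1(S\times U')=\pi_1(S)\times\pi_1(U')$. So after composing $\rho$ with an isogeny of $S$, the components of the normalized pullback of $X$ have the form $S\times X_j$, with $X_j\to A'$ finite and separable. These components are conjugate under $(\ker\rho)(k)$. If they were \'etale over $S\times A'$, then $a$ would be \'etale, because $\rho$ is the composite of a universal homeomorphism and an \'etale map. So the inductive hypothesis applies to each $X_j$, and gives finitely many $A'_l\subsetneq A'$.

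If $x+C$ does not lie in the branch divisor, then $f$ lifts to some $S\times X_j$ after an isogeny of its source. Hence $C\subseteq\rho(S\times A_l')$ for some $l$. The cosets in the branch divisor were treated above.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
That $(1)$ implies $(2)$ is part of \eqref{prop:directions}.

\emph{We show that $(2)$ implies $(3)$.} Let $Z\subsetneq X$ be the union of $\Sp(X)$ and the locus where $X\to A$ is ramified. Suppose that a subvariety $V\not\subseteq Z$ is not of general type. Then $K_{V'}$ is not big for some normal projective model $V'\to V$. The map $V'\to A$ is separable and generically finite, so $\Sp(V')=V'$ by \eqref{prop:not_big}. Hence $V\subseteq\Sp(X)$, a contradiction.

\emph{We show that $(1)$ implies $(4)$.} We may assume that $X$ is reduced. Let $\widetilde X\to A$ be the normal Galois closure of the separable part of $\pi$, with group $G$. Choose a dense open set $U\subseteq A$ over which $\widetilde X$ is \'etale and $X$ is normal. Over $U$, the map $\pi$ is a universal homeomorphism followed by an \'etale cover, whose sheets are permuted by $G$. For the $A_j$ we take the subvarieties given by \eqref{prop:directions} for all the quotients $\widetilde X/G'$ which are not \'etale over $A$, together with those attached in its proof to $Z=A\setminus U$.

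If $C$ lies in no $A_j$, then $x+C$ meets $U$. Let $G'\subseteq G$ be the monodromy group over $(x+C)\cap U$. Then $x+C$ lifts to $\widetilde X/G'$, so $\widetilde X/G'\to A$ is \'etale. By the Serre--Lang theorem it is an isogeny. The pullback of $X$ by it is irreducible, so $G'$ is transitive on the sheets. Thus $\pi^{-1}((x+C)\cap U)$ is irreducible. By the going-down theorem it is dense in $\pi^{-1}(x+C)$.

\emph{Finally, we show that $(3)$ and $(4)$ both fail if $(1)$ fails.} The construction is a variant of the use of partial Frobenius maps on product-quotient surfaces (cf.\ \cite{Chu25}). Choose an isogeny $\rho:A\to B\times B\times A'$, with $B\neq0$ defined over $\mathbb F_q$, and a prime $\ell\neq p$. Enlarge $q$ so that $q\equiv1\pmod\ell$, and so that there is $h\in\mathbb F_q(B)$ whose divisor is congruent modulo $\ell$ to a reduced ample divisor. Choose $h'\in k(A')$ with the same property, taking $h'=1$ if $A'=0$. Let $X$ and $X_0$ be the normalizations of $A$ in the fields obtained by adjoining $\ell$-th roots of
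\[
\rho^*\left(\frac{h(x)h'(z)}{h(y)}\right)\qquad\text{and}\qquad\rho^*\left(\frac{h(x)}{h(y)}\right)
\]
respectively, where $(x,y,z)\in B\times B\times A'$.

Pulling back by an isogeny multiplies orders of vanishing by powers of $p$. So every pullback of $X_0$ by an isogeny is irreducible, and $X\to A$ is totally ramified along an ample divisor $\Delta$. On a normal projective model $X'\to X$, each component of the preimage of $\Delta$ is ramified or contracted over $A$. Hence it appears in the divisor of the pullback of a non-zero top form on $A$. So $K_{X'}$ is big, and $X$ is of general type.

Let $\Gamma_r\subset B\times B$ be the graph of the $q^r$-power Frobenius endomorphism. The union of the $\Gamma_r$ is dense. Indeed, a function $\sum f_j(x)g_j(y)$ vanishing on $\Gamma_r$ gives a linear relation among the $f_j$ over $k(B)^{q^r}$, and the observation before \eqref{lem:isotrivial} applies. On $\Gamma_r$ we have $h(x)/h(y)=h^{1-q^r}$, which is an $\ell$-th power.

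Consequently, for general $z\in A'$, the components of $\rho^{-1}(\Gamma_r\times\{z\})_{\rm red}$ lift to $X$. The lifts are abelian varieties of positive dimension with dense union, so $(3)$ fails. Likewise, let $C_r$ be the identity component of $\rho^{-1}(\Gamma_r\times A')_{\rm red}$. Its preimage in $X_0$ has $\ell$ components. The union of the $C_r$ is dense, so $(4)$ fails.
\end{proof}

\end{document}
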